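\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\bK}{\mathbf K}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\mob}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Sym}{Sym}

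\title{Adjoint volumes of foliations and algebraic integration in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the birational invariants attached to the linear series $|kK_X+lK_{\F}|$ of a foliation $\F$ of any rank, with arbitrary singularities, on a projective variety of dimension $n$. We prove that adjoint volumes satisfy the descending chain condition, and that a single pair $(k,l)$, depending only on $n$, gives a birational map for every foliation of adjoint general type. We apply this to bound the degree of the leaves of algebraically integrable foliations of adjoint general type on $\PP^n$ linearly in their volume, and to study the limits of foliations with leaves of bounded volume. The proofs combine iterated Wronskians with the Ritt--Raudenbush basis theorem. They also give a short new proof of the boundedness of pluricanonical maps of varieties of general type.
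\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The degree of algebraic leaves}

To recognize whether all the solutions of an algebraic differential equation are algebraic, it is enough to know in advance a bound for their degree. This observation of Poincar\'e \cite{Poi} has guided the subject ever since. For foliations on $\PP^2$, the examples of Lins Neto \cite{LN} show that no bound exists in terms of the degree of the foliation and the analytic type of its singularities. One is thus led to fix also the genus of the leaves, as Painlev\'e had proposed.

Birational geometry is well suited to this form of the question. Pereira \cite{Per02} bounded the degree of the general leaf of a foliation of general type in terms of its genus and of the plurigenera of the foliation. Pereira and Svaldi \cite{PS} removed the plurigenera by working with the adjoint series $|kK_X+lK_\F|$. They also proved that limits of plane foliations with leaves of bounded genus are transversely projective. Bounds linear in the genus came later \cite{SS,Vas}. Recently Huang, Liu and Zhang \cite{HLZ} gave an algorithm that decides the algebraic integrability of foliations on surfaces.

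These results concern equations of the first order, and their proofs start from Seidenberg's reduction of singularities. Systems of equations and equations of higher order lead to foliations in higher dimension, which are the subject of this paper.

\subsection{The question of uniformity}

The bounds of \cite{PS} involve an index of the foliation, and \cite[Problem 6.8]{PS} asks for a non-vanishing statement free of it. We consider the following stronger form of that problem.

\begin{problem}\label{Pb}
Are there integers $k$ and $l$, depending only on $\dim X$, such that $|kK_X+lK_\F|$ defines a birational map as soon as some series of this kind does? Do the volumes of $K_X+aK_\F$ satisfy the descending chain condition?
\end{problem}

For the foliation with a single leaf, the first question is answered by the theorem of Hacon--M\textsuperscript{c}Kernan, Takayama and Tsuji \cite{HM,Tak,Tsu}. The second is modeled on a theorem of Hacon, M\textsuperscript{c}Kernan and Xu for pairs \cite{HMX}, and is the adjoint version of a question of Cascini and of Hacon--Langer on $\vol(K_\F)$ \cite{Cas,HL}. The term $K_X$ cannot be dropped from the first question, even on surfaces \cite{Lu}.

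On surfaces, effective birationality is due to Spicer and Svaldi \cite{SS}; see \cite{CZ,Vas,Sharp} for extensions and explicit constants. In higher dimension, Cascini, Liu, Spicer and Svaldi \cite{CLSS} obtained boundedness results, including a lower bound for adjoint volumes, for algebraically integrable foliations with log canonical singularities. These works rely on the minimal model program for foliations.

We answer both questions for all foliations, of every rank and in every dimension. We use neither a minimal model program nor a reduction of singularities for foliations.

\subsection{Adjoint forms}

Let $\F$ be a foliation of rank $r\ge1$ on a smooth complex projective variety $X$ of dimension $n$. For integers $k\ge 1$ and $l\ge0$, an \emph{adjoint form of weight $(k,l)$} is a section of $kK_X+lK_\F$ which remains regular on every smooth projective birational model of $X$. These forms make up a vector space $A_{k,l}(\F)$, a birational invariant by construction. If $\F$ has canonical singularities, it is the whole of $H^0(X,kK_X+lK_\F)$. On surfaces we thus find the spaces studied in \cite{PS}.

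Let $\deg A_{k,l}(\F)$ be the degree of the image of the map defined by $A_{k,l}(\F)$ if this image has dimension $n$, and zero otherwise. We say that $\F$ is of \emph{adjoint general type} if one of these degrees is positive. The \emph{threshold} of such a foliation, and the \emph{adjoint volume} of any foliation for a real parameter $a>0$, are
\[
\tau(\F)=\inf\Big\{\frac lk \ \Big|\ \deg A_{k,l}(\F)>0\Big\},\qquad
\vol_a(\F)=\sup_{l\le ak}\frac{\deg A_{k,l}(\F)}{k^n}.
\]
For canonical singularities, $\vol_a(\F)$ is the usual volume of $K_X+aK_\F$; see Remark \ref{R:canonical}.

\subsection{Organization of the paper and main results}

Section \ref{S:forms} sets up the language and reduces birationality to the separation of jets. Section \ref{S:Wronskians} recalls the properties of Wronskians along a foliation. In Section \ref{S:generation} we prove our main technical result, Theorem \ref{T:generation}: starting from any generators of the function field, iterated Wronskians recover all adjoint forms asymptotically.

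Iterated Wronskians are differential polynomials, and the same polynomials serve for all foliations of given rank and dimension. In Section \ref{S:uniform} we use the Ritt--Raudenbush basis theorem to transfer their non-vanishing from one member of a sequence of foliations to infinitely many others. This gives the next two statements.

\begin{THM}\label{THM:A}
Fix $n$ and a set $I\subset(0,\infty)$ satisfying the descending chain condition. Let $\F$ range over all foliations of adjoint general type on varieties of dimension $n$.
\begin{enumerate}
\item The volumes $\vol_a(\F)$, with $a\in I$, satisfy the descending chain condition.
\item The thresholds $\tau(\F)$ satisfy the ascending chain condition.
\end{enumerate}
\end{THM}

\begin{THM}\label{THM:B}
For every $n$ there are positive integers $a_n$ and $k_n$ with the following property. If $\F$ is a foliation of adjoint general type on a variety of dimension $n$, then $A_{k,l}(\F)$ defines a birational map whenever $k\ge k_n$ and $l\ge a_nk$.
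\end{THM}

For $r=n$, Theorem \ref{THM:B} is the theorem of \cite{HM,Tak,Tsu}, which we do not use. The proof given here involves no induction on the dimension, no log canonical centers and no bounded families.

Section \ref{S:families} shows that adjoint volumes are lower semicontinuous in algebraic families, whatever the singularities. In particular, adjoint general type is a Zariski open condition. Section \ref{S:leaves} returns to algebraic integration. A foliation of rank $r$ on $\PP^n$ has degree $d$ if $K_\F=\OO(d-r)$. We denote by $\vol(F)$ the canonical volume of a smooth projective model of a variety $F$; it is $2g-2$ for a curve of genus $g\ge 2$.

\begin{THM}\label{THM:C}
There is a constant $c_n$ such that the general leaf $F$ of any algebraically integrable foliation of adjoint general type on $\PP^n$, of rank $r$ and degree $d$, satisfies
\[
\deg F\le c_n\, d^{\,n-r}\vol(F).
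\]
\end{THM}

Let $\Fol(n,r,d)\subset \PP H^0(\PP^n,\bigwedge^rT_{\PP^n}\otimes\OO(d-r))$ be the closed set of twisted polyvector fields which are generically decomposable and involutive. Its points define foliations of rank $r$ and degree at most $d$.

\begin{THM}\label{THM:D}
Fix $v>0$, and let $\Sigma\subset\Fol(n,r,d)$ be the set of algebraically integrable foliations whose general leaf has volume at most $v$. A foliation in the Zariski closure of $\Sigma$ either is not of adjoint general type, or is algebraically integrable with general leaf of degree at most $c_nd^{\,n-r}v$.
\end{THM}

On surfaces, foliations which are not of adjoint general type are transversely projective \cite[Proposition 8.4]{PS}. Theorems \ref{THM:C} and \ref{THM:D} are therefore the counterparts, in all dimensions and ranks, of the degree bound and of the closure theorem of \cite{PS}.

Our constants are not explicit, and we do not treat boundary divisors. The question of Cascini and Hacon--Langer on the volume of $K_\F$ alone is not settled here; see Remark \ref{R:limits}.

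\section{Birational invariants}\label{S:forms}

\subsection{Linear systems and b-divisors}

A \emph{model} is a smooth projective variety with function field $\C(X)$. We identify a prime divisor on a model with its valuation $v$, whose ring is $\OO_v$. Following Shokurov, a \emph{b-divisor} is a function $\bD$ from prime divisors to $\Q$ with finite support on each model. We set
\[
H^0(\bD)=\{f\in\C(X)\mid v(f)+\bD(v)\ge0\text{ for all }v\}.
\]
This is a filtered intersection of finite dimensional spaces, one for each model. Hence it is computed on every sufficiently high model.

A \emph{linear system} is a non-zero finite dimensional subspace $U\subset\C(X)$. We write $UV$ for the span of the products, and define a b-divisor by
\[
\mob U(v)=-\min_{u\in U}v(u).
\]
Thus $\mob{UV}=\mob U+\mob V$, and $U\subset H^0(\bD)$ if and only if $\mob U\le\bD$. Rational linear combinations of the $\mob U$ are called \emph{Cartier}. A Cartier b-divisor \emph{descends} to every sufficiently high model, that is, it is obtained by pulling back a $\Q$-divisor on that model. An inequality between Cartier b-divisors can be checked on any model to which both descend.

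We put $\deg U=\lim_j n!\dim U^j/j^n$, in agreement with the Introduction, and call $U$ \emph{big} if $\deg U>0$. We say that $U$ \emph{separates $s$-jets} if it surjects onto $\OO_p/\mathfrak m_p^{s+1}$ at a general point $p$. A system $U$ is big if and only if it separates $1$-jets, and then $U^s$ separates $s$-jets. These notions do not change when $U$ is multiplied by a non-zero rational function.

We will use Chardin's bound \cite{Cha} for the Hilbert function of an irreducible projective variety $Z$ of dimension $m$:
\begin{equation}\label{E:Chardin}
h_Z(j)\le\deg Z\cdot\binom{j+m}{m}\qquad\text{for all }j\ge 1.
\end{equation}

\subsection{Canonical classes}

Fix a basis $D_1,\dots,D_r$, over $\C(X)$, of the rational vector fields tangent to $\F$. Define
\begin{equation}\label{E:Q}
\bQ(v)=\max\big\{-v\big(\det(D_ig_j)\big)\ \big|\ g_1,\dots,g_r\in\OO_v\big\}.
\end{equation}
If $D'$ is a basis of $T_\F$ at the generic point of $v$ and $D=\gamma D'$, then $\bQ(v)=-v(\det\gamma)$, because $T_\F$ is saturated. So on each model $\bQ$ is a canonical divisor of $\F$.

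For a model $Y$, define $\bQ_Y(v)$ by the formula \eqref{E:Q}, with the $g_j$ now taken in the local ring of $Y$ at the center of $v$. If $Y'$ dominates $Y$, then $\bQ_Y\le\bQ_{Y'}\le\bQ$.

Fix also a transcendence basis $x_1,\dots,x_n$ of $\C(X)$. The same definitions, applied to the foliation $T_X$ and the basis $\partial_i=\partial/\partial x_i$, give b-divisors $\bK$ and $\bK_Y$. The latter is the pull-back of $K_Y$. With these choices,
\[
A_{k,l}=A_{k,l}(\F)=H^0(k\bK+l\bQ).
\]
Other choices multiply this subspace of $\C(X)$ by a rational function.

\begin{lemma}\label{L:psef}
If some $A_{k,l}$ is non-zero, then $K_\F$ is pseudoeffective on every model.
\end{lemma}

\begin{proof}
Otherwise $T_\F$ has positive degree on a movable class of some model \cite{BDPP}. Its maximal destabilizing subsheaf $\mathcal G$ is semistable of positive slope, hence closed under the bracket. By \cite[Theorem 1.1]{CP}, a foliation of positive minimal slope with respect to a movable class has algebraic and rationally connected general leaves. Pass to a model on which $\mathcal G$ is given by a morphism, with general fiber $V$. Since $\mathcal G\subset\F$, the foliation $\F$ is pulled back from the base. Therefore the canonical classes of the model and of $\F$ both restrict to $K_V$. An adjoint form restricts to a pluricanonical form on $V$, and so it vanishes.
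\end{proof}

\begin{remark}\label{R:canonical}
Suppose that $\F$ has canonical singularities on $X$ and is of adjoint general type. By Lemma \ref{L:psef}, $\vol(K_X+aK_\F)$ is non-decreasing in $a$. Its continuity and Fujita's approximation theorem \cite[\S11.4]{Laz} then give $\vol_a(\F)=\vol(K_X+aK_\F)$. If $\tau(\F)>0$, the effective threshold of \cite{PS} equals $1/(1+\tau(\F))$.
\end{remark}

\begin{example}
A foliation by curves on $\PP^n$ of degree $d\ge2$ with canonical singularities has $\tau(\F)=(n+1)/(d-1)$. So the thresholds do not satisfy the descending chain condition, and Theorem \ref{THM:B} requires $a_n>n+1$.
\end{example}

\subsection{From jets to birational maps}

The proofs are organized around the following Seshadri constant.

\begin{dfn}
For $a>0$, let $\varepsilon_a(\F)$ be the supremum of the ratios $s/k$ such that $A_{k,l}$ separates $s$-jets for some $l\le ak$. It is zero if there is no such ratio.
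\end{dfn}

Note that $\varepsilon_a(\F)>0$ if and only if $\vol_a(\F)>0$, and that this holds for $a>\tau(\F)$.

\begin{lemma}\label{L:Nadel}
Suppose that $\varepsilon=\varepsilon_a(\F)>0$.
\begin{enumerate}
\item If $k-1>2n/\varepsilon$ and $l\ge a(k-1)$, then $A_{k,l}$ defines a birational map.
\item There is such a pair $(k,l)$ with $l\le ak$ and $k\le 2n/\varepsilon+2+1/a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $A_{k',l'}$ separating $s$-jets, with $l'\le ak'$, such that $\lambda=(k-1)/k'$ exceeds $2n/s$. Take a model $Y$ which computes $A_{k,l}$ and on which the moving part $M$ of $A_{k',l'}$ is free. Put $L=(k-1)K_Y+lK_\F$. Since $l\ge\lambda l'$, Lemma \ref{L:psef} shows that $L-\lambda M$ is pseudoeffective. For a rational $\lambda'\in(2n/s,\lambda)$ we can thus write $L-\lambda'M\sim_\Q A+\Gamma$, with $A$ ample and $\Gamma$ effective.

Let $p\ne p'$ be points outside $\Gamma$ at which $|M|$ separates $s$-jets. Let $\pi:\tilde Y\to Y$ be their blow-up, with exceptional divisors $E$ and $E'$. The divisors $\pi^*M-sE$ and $\pi^*M-sE'$ are nef, as in the proof of \cite[Theorem 5.1.17]{Laz}. Hence $\pi^*(L-\Gamma)-n(E+E')$ is nef and big. Nadel vanishing \cite[Theorem 9.4.8]{Laz} gives
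\[
H^1\big(\tilde Y,\OO(\pi^*(K_Y+L)-E-E')\otimes\mathcal J(\pi^*\Gamma)\big)=0.
\]
So $A_{k,l}=H^0(Y,K_Y+L)$ separates $p$ and $p'$, which proves (1).

For (2), take the least integer $l>a(2n/\varepsilon+1)$ and put $k=\lceil l/a\rceil$.
\end{proof}

\section{Wronskians}\label{S:Wronskians}

Wronskians along a foliation are a classical source of twisted sections of multiples of $K_\F$. In rank one they define the extactic divisors of \cite{Per01}.

\subsection{Basic identities}

For $j\ge1$ put
\[
\nu=\binom{j+r}{r},\qquad \mu=\binom{j+r}{r+1}=\frac{\nu j}{r+1}.
\]
The \emph{Wronskian of order $j$ along $\F$} of $f_1,\dots,f_\nu\in\C(X)$ is
\[
\Wr_j(f_1,\dots,f_\nu)=\det\big(D^\alpha f_i\big)_{|\alpha|\le j,\ 1\le i\le\nu},\qquad D^\alpha=D_1^{\alpha_1}\cdots D_r^{\alpha_r}.
\]
We write $\Wr_j(U)$ for the span of the Wronskians of elements of $U$. Everything in this subsection applies also to the foliation $T_X$. In that case we write $\Wr^X_j$, and $r,\bQ,\bQ_Y$ become $n,\bK,\bK_Y$. A system $U$ separates $s$-jets if and only if $\Wr_s^X(U)\ne0$.

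\begin{lemma}\label{L:Wr}
Let $U$ be a linear system.
\begin{enumerate}
\item $\Wr_j(hf_1,\dots,hf_\nu)=h^\nu\Wr_j(f_1,\dots,f_\nu)$ for every $h\in\C(X)$.
\item $\Wr_j(U)\subset H^0(\nu\mob U+\mu\bQ)$.
\item If $w=\Wr_1(u_0,\dots,u_r)\neq0$, then the Wronskian of order $j$ of the $\nu$ monomials of degree $j$ in $u_0,\dots,u_r$ is a non-zero constant times $w^\mu$.
\item If $U$ is very ample on a model $Y$, then $\mob{\Wr_1(U)}=(r+1)\mob U+\bQ_Y$. In particular $\bQ_Y$ is Cartier.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from the Leibniz rule.

Suppose that $D=\gamma D'$ for another basis $D'$. Since $\F$ is involutive, the operators $D^\alpha$ with $|\alpha|\le j$ are obtained from the $D'^\alpha$ by a block triangular matrix with diagonal blocks $\Sym^i\gamma$, $0\le i\le j$. Therefore
\begin{equation}\label{E:change}
\Wr_j=(\det\gamma)^\mu\,\Wr'_j.
\end{equation}
Take for $D'$ a basis of $T_\F$ at the generic point of a prime divisor $v$. Then $\Wr_j'$ sends elements of $\OO_v$ to $\OO_v$, and $v(\det\gamma)=-\bQ(v)$. Together with (1) this gives (2).

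By (1) we have $w=u_0^{r+1}\det(D_i(u_m/u_0))_{i,m\ge 1}$. In view of (1) and \eqref{E:change}, it suffices to prove (3) when $u_0=1$ and $D_iu_m=\delta_{im}$. The matrix is then triangular, with non-zero constants on the diagonal.

For (4), choose $u_0\in U$ of least valuation. The elements of $U/u_0$ are regular at the center of $v$ on $Y$, and their differentials generate $\Omega^1_Y$ there. So their Wronskians of order one generate the same fractional ideal as the determinants defining $\bQ_Y(v)$.
\end{proof}

\subsection{Seshadri constants near the threshold}

\begin{lemma}\label{L:threshold}
If $a>\tau(\F)>0$, then $\varepsilon_a(\F)\le(n+1)\big(a/\tau(\F)-1\big)$.
\end{lemma}

\begin{proof}
Suppose that $A_{k,l}$ separates $s$-jets, with $s\ge1$ and $l\le ak$. By Lemma \ref{L:Wr}(2), the space $\Wr^X_s(A_{k,l})$ contains a non-zero adjoint form $w$ of weight proportional to $(k+s/(n+1),\,l)$. The systems $w^mA_{k,l}$ are big. Letting $m\to\infty$ we find
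\[
\tau(\F)\le\frac{l}{k+s/(n+1)}\le\frac{a}{1+s/(k(n+1))}.\qedhere
\]
\end{proof}

\section{Generating adjoint forms}\label{S:generation}

\subsection{The Wronskian hull}

Let $W$ be a linear system containing $1$.

\begin{dfn}\label{D:hull}
The \emph{Wronskian hull} of $W$ is the smallest family of $\C$-subspaces $\W_c\subset\C(X)$, indexed by $c=(N,k,l)\in\mathbb N^3$, such that $1\in\W_0$, $W\subset\W_{1,0,0}$, and
\[
\W_c\W_{c'}\subset\W_{c+c'},\qquad
\Wr^X_j(\W_c)\subset\W_{\nu c+(0,\mu,0)},\qquad
\Wr_j(\W_c)\subset\W_{\nu c+(0,0,\mu)}.
\]
Here $\nu$ and $\mu$ are computed with rank $n$ in the second inclusion and with rank $r$ in the third.
\end{dfn}

Since $1\in W$, the space $\W_{N,k,l}$ increases with $N$. Lemma \ref{L:Wr}(2) gives
\begin{equation}\label{E:regular}
\W_{N,k,l}\subset H^0\big(N\mob W+k\bK+l\bQ\big).
\end{equation}
This section proves an asymptotic converse.

\begin{thm}\label{T:generation}
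Suppose that $W$ generates the field $\C(X)$, and let $P=A_{k,l}$ be non-zero, with $k\ge1$. For every $\delta>0$ there are integers $q\ge1$ and $N\le\delta q$, and $h\in\C(X)^*$, such that
\[
h\,P^q\subset\W_{N,qk,ql}.
\]
\end{thm}

The plan is borrowed from Siu's proof of the invariance of plurigenera \cite{Siu}: we start from an ample system, add the canonical classes repeatedly, and let the ample system become negligible. Wronskians take the place of the vanishing theorem. In the rest of the section $W$ generates $\C(X)$, and $\bP=\mob P$.

\subsection{Approximation on a single model}

We know that $\bP\le k\bK+l\bQ$. However, the Wronskians of order one of a very ample system on $Y$ only give $\bK_Y$ and $\bQ_Y$. The next lemma makes the discrepancy small. It is our substitute for reduction of singularities.

\begin{lemma}\label{L:approx}
There is a Cartier b-divisor $\bE$ such that, for arbitrarily small rational numbers $\epsilon\ge0$, some model $Y$ satisfies
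\[
\bP\le k\bK_Y+l\bQ_Y+\epsilon\bE.
\]
\end{lemma}

\begin{proof}
Choose models $Y_0\leftarrow Y_1\leftarrow\cdots$ such that $\bP$ and $\bQ_{Y_i}$ descend to $Y_{i+1}$. Put
\[
\bE_i=\bP-k\bK_{Y_i}-l\bQ_{Y_i},\qquad \mathbf R_i=\bK_{Y_{i+1}}-\bK_{Y_i}.
\]
Let $v$ be a prime divisor on $Y_{i+1}$. At its generic point, the pull-back of $\Omega^1_{Y_i}$ is a sublattice of $\Omega^1_{Y_{i+1}}$ of colength $\mathbf R_i(v)$. By the theory of elementary divisors, the quotient of their $r$-th exterior powers is killed by any function of valuation $\mathbf R_i(v)$. Consequently
\[
\bK(v)=\bK_{Y_i}(v)+\mathbf R_i(v),\qquad \bQ(v)\le\bQ_{Y_i}(v)+\mathbf R_i(v).
\]
As $\bP\le k\bK+l\bQ$, we get $\bE_i\le(k+l)\mathbf R_i$ on $Y_{i+1}$. Both sides descend to $Y_{i+1}$, so this holds as an inequality of b-divisors. Using $\bQ_{Y_{i+1}}\ge\bQ_{Y_i}$, we obtain
\[
\bE_{i+1}\le\bE_i-k\mathbf R_i\le\frac{l}{k+l}\,\bE_i.
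\]
Take $\bE=\bE_0$, $Y=Y_i$ and $\epsilon=(l/(k+l))^i$, which tends to zero because $k\ge1$.
\end{proof}

\subsection{From inequalities to inclusions}

By clearing denominators, we see that every linear system $U$ satisfies
\begin{equation}\label{E:clear}
hU\subset W^b\quad\text{for some }h\in\C(X)^*\text{ and }b\in\mathbb N.
\end{equation}

\begin{lemma}\label{L:integral}
If $\mob V\le\mob U$, then there are $h\in\C(X)^*$ and $b\in\mathbb N$ such that $hV^j\subset W^bU^j$ for all large $j$.
\end{lemma}

\begin{proof}
Put $S_j=H^0(j\mob U)$, so that $V^j\subset S_j$. On a suitable model $U$ is free, hence $\bigoplus S_j$ is a finite module over $\bigoplus U^j$. If it is generated in degrees at most $e$, then $S_j=U^{j-e}S_e$ for $j\ge e$. For a non-zero $u\in U$ we get $u^eV^j\subset U^jS_e$. Now apply \eqref{E:clear} to $S_e$.
\end{proof}

For a Cartier b-divisor $\bD$ and $c\in\Q_{\ge0}^3$, we write $\bD\prec c$ if
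\[
q\bD\le\mob{h\W_{qc}}
\]
for some $h\in\C(X)^*$ and some integer $q\ge1$ such that $qc$ is integral and $\W_{qc}\ne0$. The same then holds for every multiple of $q$.

Such relations can be added and multiplied by non-negative rational numbers. They persist when $\bD$ is decreased or the first coordinate of $c$ is increased. For a linear system $U$ we have $\mob U\prec(b,0,0)$ for some $b$, by \eqref{E:clear}. We also have $-\mob U\prec0$, since $-\mob U\le\mob{\C u^{-1}}$ for a non-zero $u\in U$. Thus every Cartier b-divisor satisfies $\bD\prec(N,0,0)$ for some $N$.

\subsection{Adding a canonical class}

In the following lemma, the range allowed for $s$ does not depend on $t$.

\begin{lemma}\label{L:step}
Let $U$ be very ample on a model $Y$, and suppose that $t\bP+\mob U\prec c$ for a rational $t\ge0$. For all rational numbers $0\le s\le1/(n+1)$ and $\eta>0$,
\begin{align*}
t\bP+\mob U+s\bQ_Y&\prec c+(\eta,0,s),\\
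t\bP+\mob U+s\bK_Y&\prec c+(\eta,s,0).
\end{align*}
\end{lemma}

\begin{proof}
We prove the first relation, for $s>0$. The second is obtained in the same way with $\Wr^X$.

Let $q$ be sufficiently divisible, and put $e=qs(r+1)\le q$ and $V=P^{qt}U^{q-e}$. Then $\mob{VU^e}=q(t\bP+\mob U)$. By the hypothesis and Lemma \ref{L:integral}, there is an integer $b$ such that, for all large $j$,
\[
h_jV^jU^{ej}\subset\W_{jqc+(b,0,0)}
\]
for some $h_j\in\C(X)^*$. Take $f\in V$ and $u_0,\dots,u_r\in U$ with $w=\Wr_1(u_0,\dots,u_r)\ne0$. Apply $\Wr_{ej}$ to the products of $h_jf^j$ with the monomials of degree $ej$ in the $u_i$. For this order, $\mu=\nu jqs$. By items (1) and (3) of Lemma \ref{L:Wr},
\[
h_j^\nu f^{j\nu}w^\mu\in\W_{c'},\qquad c'=\nu jq\Big(c+\Big(\frac b{jq},0,s\Big)\Big).
\]
Letting $f$ and the $u_i$ vary, and using Lemma \ref{L:Wr}(4), we find
\[
\mob{h_j^{-\nu}\W_{c'}}\ge j\nu\mob V+\mu\big((r+1)\mob U+\bQ_Y\big)=\nu jq\big(t\bP+\mob U+s\bQ_Y\big).
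\]
It remains to choose $j$ with $b/(jq)\le\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{T:generation}}

We may assume that $\delta$ is rational. Let $\bE$ be as in Lemma \ref{L:approx}. Choose $\epsilon$ and $Y$ as in that lemma, with $\epsilon$ so small that $\epsilon\bE\prec(\delta/4,0,0)$. Let $U$ be very ample on $Y$, and put $s=1/(2(n+1)(k+l))$.

Suppose that $t\bP+\mob U\prec c$. Apply Lemma \ref{L:step} with $\eta=s\delta/4$, once to add $2sk\bK_Y$ and once to add $2sl\bQ_Y$. The average of the two relations is
\[
t\bP+\mob U+s(k\bK_Y+l\bQ_Y)\prec c+s(\delta/4,k,l).
\]
Adding $s\epsilon\bE\prec s(\delta/4,0,0)$, we deduce
\[
(t+s)\bP+\mob U\prec c+s(\delta/2,k,l).
\]
Start from a relation $\mob U\prec(N_0,0,0)$ and iterate. Since $-\mob U\prec0$, we obtain $t\bP\prec(N_0+t\delta/2,tk,tl)$ for arbitrarily large $t$. Hence $\bP\prec(3\delta/4,k,l)$.

By Lemma \ref{L:integral} there are $q_0$ and $b$ such that, for every large multiple $q$ of $q_0$, the space $\W_{3\delta q/4+b,\,qk,\,ql}$ contains $hP^q$ for some $h\neq0$. For large $q$ we have $3\delta q/4+b\le\delta q$. \qed

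\section{Uniformity}\label{S:uniform}

\subsection{Differential polynomials}

Fix $n$ and $r$. Let
\[
\mathcal R=\C(x_1,\dots,x_n)\{y,\ b_{ij}\}_{1\le i\le r,\ 1\le j\le n}
\]
be the ring of differential polynomials in the indeterminates $y$ and $b_{ij}$, for the derivations $\partial_1,\dots,\partial_n$.

\begin{dfn}
A \emph{presentation} $u$ of a foliation $\F$ on $X$ consists of a transcendence basis $x_1,\dots,x_n$ of $\C(X)$, an element $y\in\C(X)$, and a basis $D_i=\sum_jb_{ij}\partial_j$ of the rational vector fields tangent to $\F$. It is \emph{birational} if $\C(X)=\C(x,y)$. We denote by $\W(u)$ the Wronskian hull of the span $W$ of $1,x_1,\dots,x_n,y$.
\end{dfn}

A presentation gives a homomorphism of differential rings $\mathcal R\to\C(X)$, written $\Phi\mapsto\Phi(u)$. Definition \ref{D:hull} makes sense in $\mathcal R$, and yields subspaces $\W_c\subset\mathcal R$ that depend only on $n$ and $r$. The homomorphism commutes with products and Wronskians, so it maps $\W_c$ onto $\W_c(u)$.

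\begin{prop}\label{P:transfer}
Let $u_0$ be a birational presentation of a foliation $\F_0$, and suppose that $P=A_{k,l}(\F_0)$ is big. For every $\delta\in(0,1)$ there are integers $q\ge1$ and $N\le\delta q$, and $\Phi\in\mathcal R$ with $\Phi(u_0)\ne0$, having the following property. If $u$ is a presentation of any foliation of the same rank and dimension, and $\Phi(u)\ne0$, then $\W_{N,qk,ql}(u)$ separates $q$-jets and
\[
\deg\W_{N,qk,ql}(u)\ge(1-\delta)\,q^n\deg P.
\]
\end{prop}

\begin{proof}
Take $q$ and $N$ from Theorem \ref{T:generation}, and put $c=(N,qk,ql)$. The system $\W_c(u_0)$ contains $hP^q$. So it separates $q$-jets, and some $\Phi_1\in\Wr_q^X(\W_c)$ does not vanish at $u_0$. Moreover, for a large $j$,
\[
m=\dim\W_c(u_0)^j\ge(1-\delta)\,q^n\deg P\cdot\binom{j+n}{n}.
\]
Choose $f_1,\dots,f_m\in\W_c^{\,j}$ whose values at $u_0$ are linearly independent over $\C$. Their Taylor series at a general point are then independent. Hence some $m\times m$ minor $\Phi_2$ of the matrix $(\partial^\alpha f_i)$ does not vanish at $u_0$.

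Put $\Phi=\Phi_1\Phi_2$. If $\Phi(u)\ne0$, then $\W_c(u)$ separates $q$-jets, so it is big, and $\dim\W_c(u)^j\ge m$. The bound on the degree follows from \eqref{E:Chardin}.
\end{proof}

The basis theorem of Ritt and Raudenbush \cite[Chapter III, \S4]{Kol} states that the radical differential ideals of $\mathcal R$ satisfy the ascending chain condition. We use it in the following form.

\begin{lemma}\label{L:Ritt}
For every sequence $u_1,u_2,\dots$ of presentations of foliations of rank $r$ in dimension $n$, there is an index $i_0$ with the following property. If $\Phi\in\mathcal R$ and $\Phi(u_{i_0})\ne0$, then $\Phi(u_i)\ne0$ for infinitely many $i$.
\end{lemma}

\begin{proof}
The sets $J_m=\{\Phi\mid\Phi(u_i)=0\text{ for all }i\ge m\}$ form an ascending chain of radical differential ideals. Let it be constant from $i_0$ on. A polynomial vanishing at all but finitely many $u_i$ lies in $J_{i_0}$, and so it vanishes at $u_{i_0}$.
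\end{proof}

\subsection{A lower bound for Seshadri constants}

Suppose that $A_{k',l'}(\F)$ defines a birational map. Then $n+2$ general elements $\sigma_0,\dots,\sigma_{n+1}$ of it give a birational presentation $u$, with $x_j=\sigma_j/\sigma_0$ and $y=\sigma_{n+1}/\sigma_0$. We say that $u$ has \emph{weight} $(k',l')$. Since $\sigma_0W\subset A_{k',l'}(\F)$, the inclusion \eqref{E:regular} gives
\begin{equation}\label{E:weight}
\sigma_0^N\,\W_{N,k,l}(u)\subset A_{Nk'+k,\;Nl'+l}(\F).
\end{equation}

\begin{thm}\label{T:Seshadri}
Fix $n$ and a set $I\subset(0,\infty)$ satisfying the descending chain condition. There is $\epsilon>0$ such that, for every foliation $\F$ in dimension $n$ and every $a\in I$, either $\varepsilon_a(\F)=0$ or $\varepsilon_a(\F)\ge\epsilon$.
\end{thm}

\begin{proof}
Suppose that the numbers $\varepsilon_i=\varepsilon_{a_i}(\F_i)$ are positive and tend to zero. After passing to a subsequence, the rank of $\F_i$ is constant and the sequence $a_i$ is non-decreasing. By Lemma \ref{L:Nadel}, each $\F_i$ has a birational presentation $u_i$ of weight $(k_i,l_i)$, with
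\begin{equation}\label{E:ki}
l_i\le a_ik_i,\qquad k_i\le\frac{2n}{\varepsilon_i}+C,\qquad C=2+\frac1{\min I}.
\end{equation}
Let $i_0$ be given by Lemma \ref{L:Ritt}. Choose a big system $A_{k,l}(\F_{i_0})$ with $l\le a_{i_0}k$, and apply Proposition \ref{P:transfer} to it with $\delta=1/(4n)$. We get $q$, $N$ and $\Phi$, and $\Phi(u_i)\ne0$ for infinitely many $i>i_0$.

For these $i$, the inclusion \eqref{E:weight} shows that $A_{Nk_i+qk,\,Nl_i+ql}(\F_i)$ separates $q$-jets. Since $a_{i_0}\le a_i$, we have $Nl_i+ql\le a_i(Nk_i+qk)$. By the definition of $\varepsilon_i$,
\[
\frac1{\varepsilon_i}\le\frac{Nk_i+qk}{q}\le\frac{k_i}{4n}+k\le\frac1{2\varepsilon_i}+C+k.
\]
Thus $1/\varepsilon_i\le2(C+k)$ for infinitely many $i$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{THM:A}}

For (1), suppose that the volumes $v_i=\vol_{a_i}(\F_i)$ decrease strictly. They are then positive. We may again assume that the rank is constant and that $a_i$ is non-decreasing. Choose presentations $u_i$ as in \eqref{E:ki}. By Theorem \ref{T:Seshadri}, the $k_i$ are now bounded by a constant $\kappa$. Let $i_0$ be given by Lemma \ref{L:Ritt}.

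Take any big $P=A_{k,l}(\F_{i_0})$ with $l\le a_{i_0}k$, and any $\delta\in(0,1)$. Let $q$, $N$ and $\Phi$ be given by Proposition \ref{P:transfer}. There is $i>i_0$ with $\Phi(u_i)\ne0$. From \eqref{E:weight} we get
\[
v_{i_0+1}\ge v_i\ge\frac{(1-\delta)\,q^n\deg P}{(Nk_i+qk)^n}\ge\frac{(1-\delta)\deg P}{(\delta\kappa+k)^n}.
\]
Let $\delta$ tend to zero, and then take the supremum over $P$. This gives $v_{i_0+1}\ge v_{i_0}$, a contradiction.

For (2), suppose that the thresholds $\tau_i=\tau(\F_i)$ increase strictly. We may assume that they are positive. Choose $a_i\in(\tau_i,\tau_{i+1})$ with $a_i/\tau_i\to1$. The set of the $a_i$ satisfies the descending chain condition. The numbers $\varepsilon_{a_i}(\F_i)$ are positive, and they tend to zero by Lemma \ref{L:threshold}. This contradicts Theorem \ref{T:Seshadri}. \qed

\subsection{Proof of Theorem \ref{THM:B}}

A set of real numbers satisfying the ascending chain condition is bounded above. So there is an integer $a_n$ greater than all the thresholds in dimension $n$. Theorem \ref{T:Seshadri}, applied to $I=\{a_n\}$, gives $\epsilon>0$ such that $\varepsilon_{a_n}(\F)\ge\epsilon$ for every $\F$ of adjoint general type. By Lemma \ref{L:Nadel}(1), any integer $k_n>2n/\epsilon+1$ has the required property. \qed

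\begin{remark}\label{R:limits}
The presence of $K_X$ is used twice: for the vanishing theorem in Lemma \ref{L:Nadel}, and for the inequality $l/(k+l)<1$ in Lemma \ref{L:approx}. For this reason the argument gives no lower bound for the volume of $K_\F$ alone.
\end{remark}

\section{Semicontinuity}\label{S:families}

\subsection{Families}

Let $\pi:\mathscr X\to T$ be a smooth projective morphism with connected fibers $X_t$ of dimension $n$, over a possibly reducible variety $T$. A \emph{family of foliations} of rank $r$ consists of a line bundle $\mathscr L$ on $\mathscr X$ and a section $\xi$ of $\bigwedge^rT_{\mathscr X/T}\otimes\mathscr L$ whose restriction to each fiber is non-zero, generically decomposable and involutive. We allow $\xi|_{X_t}$ to vanish along divisors. It defines a foliation $\F_t$ such that $\mathscr L|_{X_t}-K_{\F_t}$ is effective.

\subsection{Adjoint volumes in families}

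\begin{thm}\label{T:lsc}
For every $a>0$, the function $t\mapsto\vol_a(\F_t)$ is lower semicontinuous in the Zariski topology. In particular, the set of $t$ for which $\F_t$ is of adjoint general type is Zariski open.
\end{thm}

\begin{proof}
Let $0\in T$ and $0\le v<\vol_a(\F_0)$. Choose $P=A_{k,l}(\F_0)$ with $l\le ak$ and $\deg P>vk^n$. After shrinking $T$ we may embed $\mathscr X$ in $\PP^m\times T$, with hyperplane class $H$. Fix $e$ such that $(e-1)H-kK_{X_t}-l\mathscr L$ is ample on every fiber. Then fix a rational $\delta\in(0,1)$ with
\begin{equation}\label{E:delta}
(1-\delta)\deg P-n\delta e^{n-1}H^n>vk^n.
\end{equation}

Let $x_1,\dots,x_n,y$ be ratios of general linear forms, with a common denominator. After renumbering, $\xi(dx_1\wedge\dots\wedge dx_r)$ is non-zero on $X_0$. Trivialize $\mathscr L$ near a general point of $X_0$, and let $D_i$ be the contraction of $\xi$ with $\bigwedge_{j\le r,\,j\ne i}dx_j$. These data give a birational presentation $u_0$ of $\F_0$. Let $q$, $N$ and $\Phi$ be given by Proposition \ref{P:transfer}.

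Consider the open subset of $\mathscr X$ where all the data are regular, $x$ is \'etale on the fibers, the $D_i$ are independent, and $\Phi$, evaluated with the derivations along the fibers, does not vanish. It meets $X_0$, and its image in $T$ is open. For $t$ in this image we have a presentation $u_t$ of $\F_t$ with $\Phi(u_t)\ne0$.

Fix such a $t$, and a model of $X_t$ on which $\frac1q\mob{\W_{N,qk,ql}(u_t)}$ descends to a nef divisor $M$. Then $M^n\ge(1-\delta)\deg P$. Represent $H$ by the zero divisor of the common denominator. By \eqref{E:regular}, the Cartier b-divisor $M-\delta H$ is at most $k\bK+l\bQ$. So the sections of $j(M-\delta H)$ are adjoint forms of weight $(jk,jl)$.

The same inequality shows that $\W_{N,qk,ql}(u_t)$ is a system of sections of $q(H+kK_{X_t}+l\mathscr L)$ on $X_t$. Hence $eH-M$ is pseudoeffective, and $M^{n-1}\cdot H\le e^{n-1}H^n$. Siu's inequality \cite[Theorem 2.2.15 and its proof]{Laz} and \eqref{E:delta} now give
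\[
\vol(M-\delta H)\ge M^n-n\delta\,M^{n-1}\cdot H>vk^n.
\]
By Fujita's approximation theorem, $\vol_a(\F_t)>v$.
\end{proof}

\section{Foliations with algebraic leaves}\label{S:leaves}

\subsection{Proof of Theorem \ref{THM:C}}

Put $k=k_n$ and $l=a_nk_n$. By Theorem \ref{THM:B}, general elements $\sigma_0,\dots,\sigma_n$ of $A_{k,l}(\F)$ define a dominant map $\psi:\PP^n\dashrightarrow\PP^n$. They are homogeneous polynomials of degree
\[
e=l(d-r)-k(n+1)\le ld.
\]
Let $F$ be the closure of a general leaf, and let $G$ be the closure of its image under $\psi$. The map $\psi$ is a local isomorphism at a general point of $F$, so $\dim G=r$.

Take a model on which $\F$ is given by a morphism with connected fibers. Its general fiber $F'$ is a smooth model of $F$. The canonical classes of the model and of $\F$ both restrict to $K_{F'}$. So the $\sigma_i$ restrict to sections of $(k+l)K_{F'}$, and
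\[
\deg G\le(k+l)^r\vol(F).
\]

A general linear subspace $\Lambda\subset\PP^n$ of dimension $n-r$ meets $F$ transversely in $\deg F$ points, at which $\psi$ is a local isomorphism. At each of them, $\psi|_\Lambda$ is transverse to a smooth branch of $G$. These intersections persist when $G$ is moved by a general projective transformation close to the identity. By Kleiman's transversality theorem and B\'ezout's theorem, $\psi$ sends at most $e^{n-r}\deg G$ points of $\Lambda$ to a general translate of $G$. Therefore
\[
\deg F\le e^{n-r}\deg G\le(k+l)^n\,d^{\,n-r}\vol(F),
\]
and we can take $c_n=(k+l)^n$. \qed

\subsection{Leaves of bounded degree}

The following standard fact can also be read off from the operators $D^\alpha$.

\begin{lemma}\label{L:closed}
For every $B>0$, the algebraically integrable foliations with general leaf of degree at most $B$ form a closed subset of $\Fol(n,r,d)$.
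\end{lemma}

\begin{proof}
As in the proof of Theorem \ref{T:lsc}, locally on $\Fol(n,r,d)$ there are polynomial vector fields $D_1,\dots,D_r$ on $\C^n$ which depend regularly on the parameter and generically span the foliation. Consider the matrix $(D^\alpha f)$, where $\alpha\in\mathbb N^r$ and $f$ runs over the monomials of degree at most $j$. Let $\rho_j$ be its rank over $\C(x)$.

At a point where the $D_i$ are independent, the rank of this matrix is the value at $j$ of the Hilbert function of the Zariski closure of the leaf. It is at most $\rho_j$, with equality at a general point. By \eqref{E:Chardin} and the asymptotics of Hilbert functions, the general leaf is algebraic of degree at most $B$ if and only if $\rho_j\le B\binom{j+r}{r}$ for all $j$. These conditions are closed.
\end{proof}

\subsection{Proof of Theorem \ref{THM:D}}

Let $\Omega\subset\Fol(n,r,d)$ be the set of foliations of adjoint general type. It is open by Theorem \ref{T:lsc}, so $\overline\Sigma\cap\Omega$ is contained in the closure of $\Sigma\cap\Omega$. By Theorem \ref{THM:C}, every foliation in $\Sigma\cap\Omega$ has general leaf of degree at most $c_nd^{\,n-r}v$. By Lemma \ref{L:closed}, every foliation in the closure of $\Sigma\cap\Omega$ is algebraically integrable and satisfies the same bound. \qed

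\end{document}
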